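# Multiplicative functions along Beatty sequences: a proof of Frantzikinakis's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Frantzikinakis's conjecture that bounded real multiplicative functions evaluated at $\lfloor\alpha_1n\rfloor,\dots,\lfloor\alpha_kn\rfloor$ are uncorrelated in logarithmic mean when $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\mathbb Q$. This was known only for $k\le2$. We obtain the stronger conclusion that the unweighted averages converge at almost all scales. We also show that all odd-order Liouville correlations along Beatty sequences vanish in this sense, with no hypothesis on the slopes.

## 1. Introduction

Throughout, $\alpha_1,\dots,\alpha_k>0$ and $\beta_1,\dots,\beta_k\in\mathbb R$ are fixed. The functions $f_1,\dots,f_k$ are multiplicative, satisfy $|f_i|\le1$, and are extended by zero to the non-positive integers. Put
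$$A(n)=\prod_{i=1}^kf_i(\lfloor\alpha_in+\beta_i\rfloor),\qquad C(X)=\frac1X\sum_{1\le n\le X}A(n).$$
The *logarithmic mean* of $A$ is $\lim_{X\to\infty}\frac1{\log X}\sum_{n\le X}A(n)/n$. We write $\lambda$ for the Liouville function and $M(f)$ for the mean value of $f$.

### Previous results

Teräväinen and Walker [TW, Conjecture 1.1 and the remarks after it] record two conjectures, both with $\beta_i=0$. The first is due to Frantzikinakis.

**Conjecture F.** If $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\mathbb Q$ and the $f_i$ are real, then $A$ has logarithmic mean $\prod_iM(f_i)$.

**Conjecture TW.** If $\alpha_i/\alpha_j\notin\mathbb Q$ for all $i\ne j$ and every $f_i=\lambda$, then $A$ has logarithmic mean $0$.

Crnčević, Hernández, Rizk, Sereesuchart and Tao [CHRST] treated $\lambda(n)\lambda(\lfloor\alpha n\rfloor)$. The main theorem of [TW] proves both conjectures for $k=2$, with arbitrary $\beta_i$. For $k\ge3$, [TW, Theorem 1.6] bounds the error in Conjecture F by $1-\eta$, for some $\eta>0$ depending on the slopes. It does the same for certain dependent slopes. To our knowledge, both conjectures were open for every $k\ge3$.

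For integer slopes, Tao [T] proved the logarithmic two-point Chowla conjecture. Tao and Teräväinen proved the odd-order cases, logarithmically [TT1] and at almost all scales [TT2]. The recent unweighted estimates of OpenAI [O] and Lichtman [L] concern two-point correlations with integer slopes.

### New results

For a bounded measurable function $E$ on $(0,\infty)$, define
$$\|E\|_*^2=\limsup_{T\to\infty}\ \sup_{U\ge0}\ \frac1T\int_U^{U+T}|E(e^u)|^2\,du .$$
We say that $C\to c$ *at almost all scales* if $\|C-c\|_*=0$. Partial summation gives
$$\sum_{X/\omega<n\le X}\frac{A(n)}n=\int_{X/\omega}^XC(x)\,\frac{dx}x+O(1)\qquad(1\le\omega\le X).\tag{1.1}$$
So convergence at almost all scales implies that $A$ has logarithmic mean $c$. It even gives this on the ranges $(X/\omega,X]$, with $\omega\to\infty$ arbitrarily slowly.

**Theorem 1.** *Let the $f_i$ be real. Suppose that $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\mathbb Q$, or that $\alpha_1=1$ and $\alpha_1,\dots,\alpha_k$ are linearly independent over $\mathbb Q$. Then $C\to\prod_iM(f_i)$ at almost all scales. In particular, Conjecture F holds for every $k$.*

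For cancellation, one independent slope suffices. Call $f$ *uniformly non-pretentious* if, for every Dirichlet character $\chi$,
$$\inf_{|t|\le X}\sum_{p\le X}\frac{1-\operatorname{Re}\big(f(p)\overline{\chi(p)}p^{-\mathrm it}\big)}p\longrightarrow\infty\qquad(X\to\infty).$$
The Liouville and Möbius functions have this property [MRT].

Call the slopes *Diophantine* if there are $c,\kappa>0$ such that every non-zero number $m_0+\sum_im_i\alpha_i$ with $m_i\in\mathbb Z$ has modulus at least $c(\max_i|m_i|)^{-\kappa}$. Algebraic slopes are Diophantine by Liouville's inequality.

**Theorem 2.** *Suppose that $\alpha_1\notin\mathbb Q\alpha_2+\dots+\mathbb Q\alpha_k$.*

*(a) If $f_1$ is uniformly non-pretentious, then $C\to0$ at almost all scales.*

*(b) If every $f_i=\lambda$ and the slopes are Diophantine, then for large $X$*
$$\sum_{n\le X}\frac{A(n)}n\ll\frac{\log X}{\sqrt{\log\log\log X}}.$$

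Thus, when $\alpha_1,\dots,\alpha_k$ are linearly independent, each sign pattern of $(\lambda(\lfloor\alpha_in+\beta_i\rfloor))_{i\le k}$ has logarithmic density $2^{-k}$. Theorem 2 also covers $\lambda(\lfloor\sqrt2n\rfloor)\lambda(n+1)\cdots\lambda(n+r)$ for every $r$.

**Theorem 3.** *Suppose that $f_1(p)\cdots f_k(p)=\zeta$ for all primes $p$, where $\zeta\ne1$ is a constant. Then $C\to0$ at almost all scales, for all choices of the $\alpha_i$ and $\beta_i$. In particular, Conjecture TW holds for every odd $k$.*

In the remaining cases of Conjecture TW we obtain an explicit bound that does not depend on the slopes.

**Theorem 4.** *Let $k\ge2$, let every $f_i=\lambda$, and suppose that $\alpha_1/\alpha_j\notin\mathbb Q$ for all $j\ge2$. Then*
$$\limsup_{X\to\infty}\Big|\frac1{\log X}\sum_{n\le X}\frac{A(n)}n\Big|\le1-2^{1-k}.$$
*If the logarithmic Chowla conjecture holds for $2^{k-1}$ distinct shifts, then $A$ has logarithmic mean $0$.*

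This applies to $(\sqrt2,\sqrt2+1,\sqrt3,\sqrt3+1)$, which [TW] single out as beyond their methods.

We do not prove Conjecture TW unconditionally for even $k\ge4$ when every slope lies in the rational span of the others. We also do not prove convergence of $C(X)$ at every scale.

### Method

The points $(n,\lfloor\alpha_1n+\beta_1\rfloor,\dots,\lfloor\alpha_kn+\beta_k\rfloor)$ correspond to lattice points in thin tubes around an irrational line in some $\mathbb R^d$. Multiplication by a prime $p$ sends them to the points of $p\mathbb Z^d$ in tubes $p$ times wider. These are only a proportion $p^{-d}$ of the lattice points there. However, a piece of tube of length $N\ge p$ involves only $O(N)$ values of the $f_i$, whatever $d$ is. This lets us discard the congruence condition for most $p$. A wide tube is almost translation invariant, so short-interval estimates then apply.

The removal of the congruence is modelled on Tao's entropy decrement argument [T], and Lemma 3.1 is a dual form of that argument. Comparing different scales follows [TT2]. Section 6 adapts the parity argument of [TT1], together with the idea of [FHK] of comparing averages over primes and over integers by means of Gowers norms.

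## 2. Notation and quoted results

The letter $p$ always denotes a prime. We write $G(p)=\prod_if_i(p)$, $e(x)=e^{2\pi\mathrm ix}$, $[N]=\{1,\dots,N\}$ and $\mathbb E_{t\le Y}=\frac1Y\int_0^Ydt$. Averages over finite sets are also written $\mathbb E$, and probabilistic expectation is $\mathbf E$. Floors of vectors are taken coordinatewise. Implied constants may depend on $k$, the $\alpha_i$ and the $\beta_i$.

**Wirsing's theorem** [Te, §III.4]. A multiplicative $f:\mathbb N\to[-1,1]$ has a mean value $M(f)$. It is zero if $\sum_p(1-f(p))/p=\infty$.

**Matomäki–Radziwiłł** [MR, Theorem 1]. Together with Wirsing's theorem, this gives for such $f$
$$\lim_{J\to\infty}\limsup_{Y\to\infty}\frac1Y\sum_{1\le m\le Y}\big|\mathbb E_{j\in[J]}f(m+j)-M(f)\big|=0.\tag{2.1}$$

**Matomäki–Radziwiłł–Tao** [MRT, Theorems 1.3 and 1.7]. Let $f$ be $1$-bounded, multiplicative and uniformly non-pretentious. For fixed $H\ge10$,
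$$\sup_\gamma\ \mathbb E_{x\le Y}\Big|\frac1H\sum_{x\le n\le x+H}f(n)e(\gamma n)\Big|\ll\frac{\log\log H}{\log H}+o_{Y\to\infty}(1).$$
For $f=\lambda$ the last term is $O((\log Y)^{-1/700})$, uniformly for $10\le H\le Y$.

Fix $q\in\mathbb N$, take $H=qJ$ with $J\ge10$, and detect a residue class modulo $q$ with additive characters. This yields
$$\Theta_f(q,J,Y):=\frac1Y\sum_{|m|\le Y}\big|\mathbb E_{j\in[J]}f(m+qj)\big|\ll_q(\log J)^{-1/2}+o_{Y\to\infty}(1).\tag{2.2}$$
For $f=\lambda$ the last term is $O((\log Y)^{-1/700})$, uniformly for $J\le\sqrt Y$.

**Gowers uniformity of the primes.** This is used only for Theorem 3. For a real sequence $b$, put
$$\|b\|_{U^s[N]}^{2^s}=N^{-s-1}\sum_{n\in\mathbb Z,\ m\in\mathbb Z^s}\ \prod_{\omega\in\{0,1\}^s}(b1_{[N]})(n+\omega\cdot m).$$
Let $\Lambda$ be the von Mangoldt function, $W=\prod_{p\le w}p$ and $\Lambda_W(n)=\frac W{\varphi(W)}1_{(n,W)=1}$. The work of Green, Tao and Ziegler [GT, GTZ], made quantitative in [TT3], gives for every $s\ge2$
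$$\lim_{w\to\infty}\limsup_{N\to\infty}\|\Lambda-\Lambda_W\|_{U^s[N]}=0.\tag{2.3}$$

**The box inequality.** Let $\phi:[N]^s\to\mathbb R$. For $1\le j\le s$, let $u_j:[N]^s\to\mathbb C$ be bounded by $1$ and independent of the $j$th variable. Then $s$ applications of Cauchy–Schwarz give
$$\Big|\mathbb E_{n\in[N]^s}\,\phi(n)\prod_ju_j(n)\Big|^{2^s}\le\mathbb E_{n^0,n^1\in[N]^s}\prod_{\omega\in\{0,1\}^s}\phi(n_1^{\omega_1},\dots,n_s^{\omega_s}).\tag{2.4}$$

**Lattice points.** Let $K\subset\mathbb R^d$ be bounded and convex, $x\in\mathbb R^d$ and $a\ge1$. Then $x+aK$ contains $a^d\operatorname{vol}K+O_K(a^{d-1})$ points of $\mathbb Z^d$. For $1\le r\le a\sqrt d$, there are $O_K(ra^{d-1})$ lattice points within distance $r$ of its boundary.

## 3. A maximal inequality

**Lemma 3.1.** *Let $\mathcal A$ be a finite set with $|\mathcal A|\ge2$. Let $B\ge1$, $P\ge2$ and $N\ge BP$ be integers. Let $R_p$ $(p\le P)$ be independent random variables with finite ranges. For $p\le P$ and $n\in[N]$, let $\Phi_{p,n}(\xi,r)$ be a real function of $\xi\in\mathcal A^{\mathbb Z}$ and of $r$ in the range of $R_p$. Assume that*

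1. *$|\Phi_{p,n}|\le c_p$;*
2. *$\Phi_{p,n}$ depends on $\xi$ only through the $\xi_m$ with $|m-n|\le Bp$;*
3. *$\mathbf E\,\Phi_{p,n}(\xi,R_p)=0$ for every fixed $\xi$.*

*Then*
$$\mathbf E\max_\xi\ \frac1N\sum_{n\in[N]}\sum_{p\le P}\frac{\Phi_{p,n}(\xi,R_p)}p\le200\Big(B\log|\mathcal A|\sum_{p\le P}\frac{c_p^2}p\Big)^{1/2}.$$

*Proof.* Let $\ell_p$ be the power of two with $4Bp\le\ell_p<8Bp$, and let $\ell=\max_p\ell_p<8N$. Given $s\in\{0,\dots,\ell-1\}$, call the integer intervals $[s+m2^j,s+(m+1)2^j)$ with $m\in\mathbb Z$ and $1\le2^j\le\ell$ *blocks*.

Put $\chi_s(p,n)=1$ if $[n-Bp,n+Bp]$ lies in a block of length $\ell_p$, and $\chi_s(p,n)=0$ otherwise. Its average over $s$ is $\pi_p=1-2Bp/\ell_p\ge\frac12$, independently of $n$. Hence $\sum_{n,p}\Phi_{p,n}/p$ is the average over $s$ of
$$\Psi(\xi)=\sum_{n\in[N]}\sum_{p\le P}\frac{\chi_s(p,n)}{p\,\pi_p}\Phi_{p,n}(\xi,R_p).$$
The maximum of an average is at most the average of the maxima. So it suffices to bound $\mathbf E\max\Psi$ for a fixed $s$.

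Let $\Omega$ be the union of the blocks of length $\ell$ that meet $[N]$. Then $|\Omega|\le N+2\ell\le17N$. For a block $I\subseteq\Omega$, let $\Psi_I$ be the sum of the terms of $\Psi$ with $\ell_p=|I|$ and $n\in I$. It depends only on $\xi|_I$ and on the $R_p$ with $\ell_p=|I|$.

For fixed $\xi$, the variable $\Psi_I$ is a sum over these $p$ of independent mean-zero variables, bounded by $2\ell_pc_p/p\le16Bc_p$. Hoeffding's lemma gives, for $\tau>0$,
$$\mathbf E\,e^{\tau\Psi_I(\xi)}\le e^{V_I},\qquad V_I=128B^2\tau^2\sum_{p:\ \ell_p=|I|}c_p^2 .$$
Define
$$Z_I=\sum_{\xi\in\mathcal A^I}\exp\Big(\tau\sum_{\text{blocks }J\subseteq I}\Psi_J(\xi)\Big).$$
If $|I|=1$, then $Z_I=|\mathcal A|$. Otherwise let $I',I''$ be the halves of $I$, and condition on the $R_p$ with $\ell_p<|I|$. This fixes every $\Psi_J$ with $J\subsetneq I$. The conditional expectation of $Z_I$ is therefore at most $Z_{I'}Z_{I''}e^{V_I}$. By Jensen's inequality,
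$$\mathbf E\log Z_I\le\mathbf E\log Z_{I'}+\mathbf E\log Z_{I''}+V_I .$$
We iterate this inequality. There are $|\Omega|/\ell_p\le|\Omega|/(4Bp)$ blocks of length $\ell_p$ in $\Omega$, so
$$\tau\,\mathbf E\max_\xi\Psi\le\sum_{I\subseteq\Omega,\ |I|=\ell}\mathbf E\log Z_I\le17N\Big(\log|\mathcal A|+32B\tau^2\sum_{p\le P}\frac{c_p^2}p\Big).$$
Optimising in $\tau$ gives the constant $34\sqrt{32}<200$. ∎

## 4. Widening the tube

### 4.1. Lattice form of the correlation

Let $\theta_1,\dots,\theta_d$ be a basis of the additive group generated by $\alpha_0:=1,\alpha_1,\dots,\alpha_k$. Write $\alpha_i=L_i(\theta)$, where $\theta=(\theta_1,\dots,\theta_d)$ and the $L_i$ are integer linear forms. Their coefficient vectors generate $\mathbb Z^d$, so $L=(L_0,\dots,L_k):\mathbb R^d\to\mathbb R^{k+1}$ is injective.

The $\theta_j$ are linearly independent over $\mathbb Q$. By Weyl's theorem, $t\mapsto\theta t$ (with $t$ real) therefore equidistributes in $\mathbb R^d/Q\mathbb Z^d$ for every $Q\in\mathbb N$.

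For $h=(h_0,\dots,h_k)\in\mathbb Z^{k+1}$ and $v\in\mathbb Z^d$, put
$$F_h(v)=\prod_{i=1}^kf_i(L_i(v)+h_i).$$
From now on, sums over $u$ or $v$ run over $\mathbb Z^d$.

**Lemma 4.1.** *There are a finite set $\mathcal H\subset\mathbb Z^{k+1}$ and bounded convex sets $K_h\subset\mathbb R^d$, independent of the $f_i$, such that $\sum_{h\in\mathcal H}\operatorname{vol}K_h=1$ and*
$$A(\lfloor t\rfloor)=\sum_{h\in\mathcal H}\ \sum_{v\in\theta t+K_h}F_h(v)\qquad(t\in\mathbb R).$$

*Proof.* Let
$$\Pi=\{y\in\mathbb R^{k+1}:\ -1<y_0\le0,\ \ -1<y_i-\alpha_iy_0-\beta_i\le0\ \ (1\le i\le k)\}.$$
The set $L(\theta t)+\Pi$ contains exactly one integer point $m$. It is given by $m_0=\lfloor t\rfloor$ and $m_i=\lfloor\alpha_im_0+\beta_i\rfloor$.

Choose representatives $h$ for the cosets of $L(\mathbb Z^d)$ in $\mathbb Z^{k+1}$. Every integer point is uniquely of the form $h+L(v)$. It lies in $L(\theta t)+\Pi$ exactly when $v\in\theta t+K_h$, where $K_h=\{y:h+L(y)\in\Pi\}$. This set is convex, and it is bounded because $L$ is injective.

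If $y\in K_h$, then $h+L(\lfloor y\rfloor)$ lies in the bounded set $\Pi-L([0,1]^d)$. So only finitely many $K_h$ are non-empty. Finally, $\sum_h\#(\mathbb Z^d\cap(\theta t+K_h))=1$ for all $t$. Averaging over $t$ and using Weyl's theorem gives $\sum_h\operatorname{vol}K_h=1$. ∎

For $a\in\mathbb N$ and $Y>0$, define the average over tubes of width $a$ by
$$\mathcal T_{a,Y}[\phi(h,v)]=\sum_{h\in\mathcal H}\mathbb E_{t\le Y}\,a^{-d}\sum_{v\in\theta t+aK_h}\phi(h,v),\qquad C_a(Y)=\mathcal T_{a,Y}[F_{ah}(v)].$$
Then $C_a(Y)\ll1$ uniformly in $a$ and $Y$, and $C_1(X)=C(X)+O(1/X)$.

For $|\phi|\le1$ and $w\in\mathbb Z^d$, the lattice point estimates give
$$\mathcal T_{a,Y}[1]=1+O(1/a),\qquad\mathcal T_{a,Y}[\phi(h,v+w)]=\mathcal T_{a,Y}[\phi(h,v)]+O(|w|/a).\tag{4.1}$$
There is also a constant $c_0\ge1$ such that, for $\psi:\mathbb Z\to[0,\infty)$, $1\le i\le k$ and $Y\ge a$,
$$\mathcal T_{a,Y}[\psi(L_i(v)+ah_i)]\ll\frac1Y\sum_{-c_0a\le m\le c_0Y}\psi(m).\tag{4.2}$$
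Indeed, $L_i(v)+ah_i=m$ forces $\alpha_it=m+O(a)$. This confines $t$ to a set of measure $O(a)$, and for each such $t$ there are $O(a^{d-1})$ choices of $v$.

### 4.2. The decoupling inequality

Let $P\ge2$ be an integer and $Q=\prod_{p\le P}p$. Call $(Y,P)$ *admissible* if $Y\ge P^2$ and, for $t$ uniform in $[0,Y]$, the vector $\lfloor\theta t\rfloor$ lies in each residue class modulo $Q$ with probability at most $2Q^{-d}$. For fixed $P$, this holds for all large $Y$ by Weyl's theorem.

**Proposition 4.2.** *For every $a\in\mathbb N$ and every admissible $(Y,P)$,*
$$\sum_{p\le P}\frac1p\,\big|G(p)\,C_a(Y/p)-C_{ap}(Y)\big|^2\ll_a1 .$$

*Proof.* For $h\in\mathbb Z^{k+1}$ and a bounded convex set $K$, write $S(h,K;Y)=\mathbb E_{t\le Y}\sum_{v\in\theta t+K}F_h(v)$. Since $C_a(Y)=a^{-d}\sum_hS(ah,aK_h;Y)$, it suffices to prove
$$\sum_{p\le P}\frac1p\big|G(p)S(h,K;Y/p)-p^{-d}S(ph,pK;Y)\big|^2\ll1,\tag{4.3}$$
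with constants now allowed to depend on $h$ and $K$. For $x\in\mathbb R^d$, put
$$D_p(x)=\sum_{v\in x+pK}\big(1_{v\in p\mathbb Z^d}-p^{-d}\big)F_{ph}(v).$$
A translate of $pK$ contains $O(1)$ points of $p\mathbb Z^d$ and $O(p^d)$ points of $\mathbb Z^d$. Hence $D_p(x)\ll1$.

*Step 1: multiplicativity.* We claim that
$$\mathbb E_{t\le Y}D_p(\theta t)=G(p)S(h,K;Y/p)-p^{-d}S(ph,pK;Y)+O(1/p).\tag{4.4}$$
Rescale $v$ and $t$ by $p$ in the part containing $1_{v\in p\mathbb Z^d}$. That part becomes
$$\mathbb E_{t\le Y/p}\sum_{v\in\theta t+K}\ \prod_if_i\big(p(L_i(v)+h_i)\big).$$
We have $f_i(pm)=f_i(p)f_i(m)$ unless $p\mid m$. Since $L_i(v)+h_i=\alpha_it+O(1)$, an exception requires some $\alpha_it$ to lie within $O(1)$ of $p\mathbb Z$. This happens for a proportion $O(1/p+p/Y)=O(1/p)$ of $t\le Y/p$, which proves (4.4).

*Step 2: localisation.* Let $B$ be a large integer constant, fixed in Step 3. Put $N=BP$, $z(t)=\lfloor\theta t\rfloor$ and
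$$\delta_p=\mathbb E_{t\le Y}\,\mathbb E_{n\in[N]}\,D_p(z(t)+\theta n).$$
We claim that
$$\delta_p=\mathbb E_{t\le Y}D_p(\theta t)+O(1/p).\tag{4.5}$$
Replacing $t$ by $t+n$ changes $\mathbb E_{t\le Y}D_p(\theta t)$ by $O(N/Y)=O(1/p)$.

It remains to compare the sets $\theta t+\theta n+pK$ and $z(t)+\theta n+pK$. A lattice point in their symmetric difference has the form $z(t)+u$, where $u$ is within $\sqrt d$ of the boundary of $\theta n+pK$. There are $O(p^{d-1})$ such $u$, and this set of $u$ does not depend on $t$. For each of them, admissibility shows that $z(t)+u\in p\mathbb Z^d$ with probability at most $2p^{-d}$. The average error is therefore $O(1/p)$, which proves (4.5).

By (4.4) and (4.5), it suffices to show that $\sigma^2:=\sum_{p\le P}|\delta_p|^2/p\ll1$.

*Step 3: the maximal inequality.* Let $\mathbf g=(g_1,\dots,g_k)$ range over all tuples of functions from $\mathbb Z$ to the closed square with vertices $\pm1\pm\mathrm i$. For $r\in\mathbb Z^d$, put
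$$\Phi_{p,n}(\mathbf g,r)=\operatorname{Re}\Big(\overline{\delta_p}\sum_{u\in\theta n+pK}\big(1_{u+r\in p\mathbb Z^d}-p^{-d}\big)\prod_{i=1}^kg_i(L_i(u)+ph_i)\Big),$$
$$\mathcal M(r)=\max_{\mathbf g}\ \frac1N\sum_{n\in[N]}\sum_{p\le P}\frac{\Phi_{p,n}(\mathbf g,r)}p .$$
Here the $\delta_p$ are fixed complex numbers. The function $\mathcal M$ depends only on $r\bmod Q$. It is non-negative, since $\mathbf g=0$ is allowed.

For $r=z(t)$ and $g_i(m)=f_i(L_i(z(t))+m)$, the sum over $u$ equals $D_p(z(t)+\theta n)$. Hence, by admissibility,
$$\sigma^2\le\mathbb E_{t\le Y}\mathcal M(z(t))\le2\,\mathbf E\,\mathcal M(R),\tag{4.6}$$
where $R$ is uniform on $(\mathbb Z/Q\mathbb Z)^d$. The residues $R_p=R\bmod p$ are independent and uniform.

The quantity being maximised is real-affine in each individual value $g_i(m)$. So we may restrict all these values to $\{\pm1\pm\mathrm i\}$. For $n\in\mathbb Z$, let $\xi_n$ list the values $g_i(m)$ with $1\le i\le k$ and $\lfloor m/\alpha_i\rfloor=n$. There are at most $\sum_i\lceil\alpha_i\rceil$ of them. After padding with unused entries, $\xi_n$ ranges over a fixed alphabet $\mathcal A$ of size $O(1)$.

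We now check the hypotheses of Lemma 3.1.

1. The bound holds with $c_p\ll|\delta_p|$, for the same reason that $D_p\ll1$.
2. If $u\in\theta n+pK$, then $L_i(u)+ph_i=\alpha_in+O(p)$. So the locality condition holds for a suitable constant $B$.
3. For each fixed $u$, the event $u+R\in p\mathbb Z^d$ has probability exactly $p^{-d}$.

The lemma gives $\mathbf E\,\mathcal M(R)\ll\sigma$. By (4.6), $\sigma\ll1$. ∎

### 4.3. Returning to the thin tube

**Lemma 4.3.** *Let $\Gamma\subset\mathbb C$ be either a disc $\{|z|\le r\}$ with $r\ge0$, or a single non-zero point. In the second case assume that $\sum_p|1-G(p)|/p<\infty$. If*
$$\lim_{a\to\infty}\limsup_{Y\to\infty}\operatorname{dist}(C_a(Y),\Gamma)=0,$$
*then $\|\operatorname{dist}(C,\Gamma)\|_*=0$.*

*Proof.* Suppose first that $\sum_p(1-|G(p)|)/p=\infty$, so that $\Gamma$ is a disc. Then $\sum_p(1-|f_i(p)|)/p=\infty$ for some $i$, and $|f_i|$ has mean zero by Wirsing's theorem. Each integer occurs $O(1)$ times as $\lfloor\alpha_in+\beta_i\rfloor$. Hence $C(X)\to0$, and we are done.

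Otherwise there are unimodular numbers $u_p$ with $u_p\Gamma=\Gamma$ and $\sum_p|G(p)-u_p|/p<\infty$. Put $E=\operatorname{dist}(C,\Gamma)$. Then
$$E(Y/p)\le|G(p)-u_p|+|G(p)C(Y/p)-C_p(Y)|+\operatorname{dist}(C_p(Y),\Gamma).$$
Proposition 4.2 with $a=1$ gives
$$\limsup_{Y\to\infty}\sum_{p\le P}\frac{E(Y/p)^2}p=o\Big(\sum_{p\le P}\frac1p\Big)\qquad(P\to\infty).$$
Fix $P$ and average the sum on the left over $\log Y\in[U,U+T]$. Translating the interval by $\log p$ changes each average by $O_P(1/T)$, uniformly in $U$. So the left side is at least $\|E\|_*^2\sum_{p\le P}1/p$. Letting $P\to\infty$ gives $\|E\|_*=0$. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** The first case reduces to the second by adjoining the constant function $1$ with slope $1$. In the second case we may take $d=k$, $\theta=(\alpha_1,\dots,\alpha_k)$ and $L_i(v)=v_i$ for $1\le i\le k$. Put $M=\prod_iM(f_i)$.

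Averaging (4.1) over $w\in[J]^k$ gives
$$C_a(Y)=\mathcal T_{a,Y}\Big[\prod_{i=1}^k\mathbb E_{j\in[J]}f_i(v_i+ah_i+j)\Big]+O(J/a).$$
Replace the factors by $M(f_i)$ one at a time, and use (4.1) and (4.2). This gives
$$|C_a(Y)-M|\ll\frac Ja+\sum_{i=1}^k\frac1Y\sum_{-c_0a\le m\le c_0Y}\big|\mathbb E_{j\in[J]}f_i(m+j)-M(f_i)\big| .$$
Take $J=\lceil\sqrt a\rceil$. By (2.1), $\limsup_Y|C_a(Y)-M|\to0$ as $a\to\infty$.

If $M=0$, apply Lemma 4.3 to the disc of radius $0$. If $M\ne0$, Wirsing's theorem gives $\sum_p(1-f_i(p))/p<\infty$ for every $i$. Then $\sum_p|1-G(p)|/p<\infty$, and Lemma 4.3 applies with $\Gamma=\{M\}$. ∎

**Proof of Theorem 2(a).** By hypothesis, $L_1$ is not a rational combination of $L_2,\dots,L_k$. So there is $w\in\mathbb Z^d$ with $L_2(w)=\dots=L_k(w)=0$ and $q:=L_1(w)\ge1$.

Translating $v$ by $jw$ changes only the first factor of $F_{ah}(v)$. Average (4.1) over these translations with $j\in[J]$, bound the other factors by $1$, and apply (4.2). For $Y\ge a$ we obtain
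$$|C_a(Y)|\ll J/a+\Theta_{f_1}(q,J,c_0Y).$$
Taking $J=\lceil\sqrt a\rceil$ and using (2.2), we get
$$|C_a(Y)|\ll(\log2a)^{-1/2}+o_{Y\to\infty}(1).\tag{5.1}$$
(For $a<100$ this is trivial.) Now apply Lemma 4.3 to the disc of radius $0$. ∎

**Proof of Theorem 2(b).** We first make admissibility quantitative. Each $\theta_j$ is an integer combination of $1,\alpha_1,\dots,\alpha_k$. Hence $|m\cdot\theta|\gg|m|^{-\kappa}$ for all non-zero $m\in\mathbb Z^d$.

The condition $\lfloor\theta t\rfloor\equiv r\pmod Q$ says that $\theta t/Q$ lies in a given cube of side $1/Q$ in $\mathbb R^d/\mathbb Z^d$. The indicator of an arc of length $1/Q$ is majorised by Selberg's trigonometric polynomial of degree $D$, which has mean $1/Q+1/(D+1)$ [Mo, Chapter 1].

Take $D=3dQ$ and multiply $d$ such polynomials. The product is non-negative and has mean at most $e^{1/3}Q^{-d}$, so all its Fourier coefficients obey the same bound. For each of its $O(Q^d)$ non-zero frequencies $m$,
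$$\mathbb E_{t\le Y}\,e(t\,m\cdot\theta/Q)\ll Q^{1+\kappa}/Y .$$
The probability of the residue class is therefore at most $e^{1/3}Q^{-d}\big(1+O(Q^{d+1+\kappa}/Y)\big)$. Since $Q\le4^P$, there is $c_1>0$ such that, for large $X$ and $P=\lfloor c_1\log X\rfloor$, the pair $(Y,P)$ is admissible for all $Y\ge\sqrt X$.

For $f_1=\lambda$ and $a\le P$, the last term in (5.1) is $O((\log Y)^{-1/700})$. Since $\sum_p1/(p\log p)$ converges, we get $\sum_{p\le P}|C_p(Y)|^2/p\ll1$. As $|G(p)|=1$, Proposition 4.2 gives
$$\sum_{p\le P}\frac{|C(Y/p)|^2}p\ll1\qquad(Y\ge\sqrt X).$$
Integrate against $dY/Y$ over $[\sqrt X,X^2]$. For each $p\le P$, the variable $Y/p$ covers $[\sqrt X,X]$. Therefore
$$\int_{\sqrt X}^X|C(x)|^2\frac{dx}x\ll\frac{\log X}{\log\log\log X}.$$
Apply this to $X^{1/2^j}$ for all $j\ge0$ with $2^j\le\sqrt{\log X}$, and bound the remaining initial range trivially. This gives the same bound for the integral over $[1,X]$. Cauchy–Schwarz and (1.1) finish the proof. ∎

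## 6. Proof of Theorem 3

If $|\zeta|<1$, then $C(X)\to0$ by the first paragraph of the proof of Lemma 4.3. So assume $|\zeta|=1$. Put $\rho_a(X)=C_a(aX)$. These functions are bounded uniformly in $a$.

**Lemma 6.1.** *For every $\varepsilon>0$ there is $W=\prod_{p\le w}p$ such that, for every $a\in\mathbb N$,*
$$\limsup_{N\to\infty}\ \limsup_{X\to\infty}\Big|\frac1N\sum_{n\le N}\big(\Lambda(n)-\Lambda_W(n)\big)\rho_{an}(X)\Big|\le\varepsilon .$$

*Proof.* All implied constants in this proof are independent of $a$ and $W$.

*Step 1: $C_{an}$ is an average of correlation sequences in $n$.* Choose $0<\eta<1$ so that $|L_i|<\frac12$ on $(-\frac\eta2,\frac\eta2)^d$ for all $i$. For $x\in\mathbb R^d$, put
$$\widetilde F_h(x)=\prod_{l=1}^d1_{\operatorname{dist}(x_l,\mathbb Z)<\eta/2}\ \prod_{i=1}^kf_i\big(\lfloor L_i(x)+h_i+\tfrac12\rfloor\big).$$
This equals $F_h(v)$ on the cube $v+(-\frac\eta2,\frac\eta2)^d$ for each $v\in\mathbb Z^d$, and it vanishes off these cubes. The lattice point estimates give
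$$C_{an}(Y)=\eta^{-d}\sum_{h\in\mathcal H}\int_{K_h}\mathbb E_{t\le Y}\widetilde F_{anh}(\theta t+any)\,dy+O(1/n).\tag{6.1}$$
For $x=\theta t+any$ we have
$$x_l=\theta_l\Big(t+n\frac{ay_l}{\theta_l}\Big),\qquad L_i(x)+anh_i=\alpha_i\Big(t+n\frac{a(L_i(y)+h_i)}{\alpha_i}\Big).$$
Hence, with $s=k+d$,
$$\widetilde F_{anh}(\theta t+any)=\prod_{j=1}^sg_j(t+n\tau_j).$$
Here the $g_j$ are fixed functions bounded by $1$, and the real numbers $\tau_j=O(a)$ do not depend on $n$ or $t$.

*Step 2: a generalised von Neumann inequality.* Let $b$ be real and supported on $[N]$. We claim that
$$\Big|\sum_nb(n)\,\mathbb E_{t\le Y}\prod_{j=1}^sg_j(t+n\tau_j)\Big|\ll N\|b\|_{U^{s+1}[N]}+o_{Y\to\infty}(1),\tag{6.2}$$
where the last term is uniform for bounded $\tau_j$.

Write $n=n_0+n_1+\dots+n_s$, summing over $n_0\in\mathbb Z$ and averaging over $n_1,\dots,n_s\in[N]$. Only $O(N)$ values of $n_0$ contribute. Translate $t$ by $-\sum_{l\ge1}n_l\tau_l$, at a cost of $o_{Y\to\infty}(1)$. The factor $g_j$ is then independent of $n_j$.

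Apply (2.4) for each $n_0$ and $t$, and then Hölder's inequality in $n_0$. Up to $o_{Y\to\infty}(1)$, the left side of (6.2) is
$$\ll N\Big(N^{-s-1}\sum_{m\in\mathbb Z^s,\ |m_j|<N}\Big|\sum_n\prod_{\omega\in\{0,1\}^s}b(n+\omega\cdot m)\Big|\Big)^{1/2^s}.$$
The sum over $m$ of the squares of the inner sums equals $N^{s+2}\|b\|_{U^{s+1}[N]}^{2^{s+1}}$. Cauchy–Schwarz in $m$ proves (6.2).

*Step 3: conclusion.* Let $b=\Lambda-\Lambda_W$ and $\gamma_W=\limsup_N\|b\|_{U^{s+1}[N]}$. Since $\sum_{n\le N}|b(n)|/n=o(N)$, (6.1) and (6.2) give
$$\limsup_{N\to\infty}\limsup_{Y\to\infty}\Big|\frac1N\sum_{n\le N}b(n)C_{an}(Y)\Big|\ll\gamma_W.\tag{6.3}$$
It remains to handle the dependence on $n$ of the cutoff in $\rho_{an}(X)=C_{an}(anX)$. Directly from the definition,
$$|C_{an}(Y)-C_{an}(Y')|\ll(Y'-Y)/Y'\qquad(Y\le Y').$$
Split $(0,N]$ into $J$ equal intervals. On the $j$th interval, $\rho_{an}(X)=C_{an}(ajNX/J)+O(1/j)$. By the prime number theorem, the sum of $|b(n)|$ over this interval is at most $(2+o(1))N/J$.

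Each interval is a difference of two initial segments, so (6.3) applies to it. The double limit in the lemma is therefore $\ll J\gamma_W+(\log2J)/J$. Choose $J$ large, and then choose $W$ by (2.3). ∎

We now prove the theorem. Choose intervals $I_\nu\subset[0,\infty)$, with lengths tending to infinity, on which the mean of $|C(e^u)|^2$ tends to $\|C\|_*^2$. By a diagonal argument we may assume that all the limits
$$\langle\rho_a,\rho_{a'}\rangle=\lim_{\nu\to\infty}\frac1{|I_\nu|}\int_{I_\nu}\rho_a(e^u)\overline{\rho_{a'}(e^u)}\,du$$
exist. They define a seminorm $\|\cdot\|$ on the span of the $\rho_a$. It satisfies $\|\rho_1\|=\|C\|_*$ and $\|E\|\le\limsup_{X\to\infty}|E(X)|$. Error terms below are measured in this seminorm.

The $p$th difference in Proposition 4.2 is $(\zeta\rho_a-\rho_{ap})(Y/(ap))$. Translating all the $I_\nu$ by a fixed amount does not change the limits above. So, averaging that proposition over $\log Y\in I_\nu$ and then letting $P\to\infty$, we get
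$$\sum_p\frac{\|\rho_{ap}-\zeta\rho_a\|^2}p\ll_a1.\tag{6.4}$$

Fix $\varepsilon>0$ and take $W$ from Lemma 6.1. Let $\mathcal Q$ be a finite non-empty set of primes not dividing $W$, and put $\mathcal L=\sum_{q\in\mathcal Q}1/q$. Let
$$e_p=\sum_{a\in\mathcal Q\cup\{1\}}\|\rho_{ap}-\zeta\rho_a\|^2 .$$
Then $\sum_pe_p/p<\infty$. By partial summation, there is a sequence of $N\to\infty$ along which $\sum_{p\le N}e_p\log p=o(N)$. We work along this sequence.

Let $a\in\mathcal Q\cup\{1\}$. Cauchy–Schwarz and the prime number theorem give
$$\zeta\rho_a=\frac aN\sum_{n\le N/a}\Lambda(n)\rho_{an}+o(1).$$
Apply Lemma 6.1 and use $\Lambda_W(an)=\Lambda_W(n)$. This gives
$$\zeta\rho_a=\frac aN\sum_{m\le N,\ a\mid m}\Lambda_W(m)\rho_m+O(\varepsilon)+o(1),$$
with an absolute implied constant. Average over $a=q\in\mathcal Q$ with weights $1/(q\mathcal L)$, and subtract the case $a=1$:
$$\zeta\Big(\frac1{\mathcal L}\sum_{q\in\mathcal Q}\frac{\rho_q}q-\rho_1\Big)=\frac1N\sum_{m\le N}\Lambda_W(m)\rho_m\Big(\frac1{\mathcal L}\sum_{q\in\mathcal Q}1_{q\mid m}-1\Big)+O(\varepsilon)+o(1).$$

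Under the weight $\Lambda_W$, the events $q\mid m$ are asymptotically independent, with probabilities $1/q$. So the last bracket has mean square at most $1/\mathcal L+o(1)$. By Cauchy–Schwarz, the right side is $O(\mathcal L^{-1/2}+\varepsilon)+o(1)$.

By (6.4) with $a=1$ and Cauchy–Schwarz, the left side is $\zeta(\zeta-1)\rho_1+O(\mathcal L^{-1/2})$. Thus
$$|\zeta-1|\,\|C\|_*\ll\mathcal L^{-1/2}+\varepsilon .$$
Let $\mathcal L\to\infty$ and then $\varepsilon\to0$. Since $\zeta\ne1$, we conclude that $\|C\|_*=0$. ∎

## 7. Proof of Theorem 4

For $2\le l\le k$, the forms $L_1$ and $L_l$ are not proportional. So there are $w_l\in\mathbb Z^d$ with $L_l(w_l)=0$ and $L_1(w_l)\ge1$. After rescaling, we may assume that all the $L_1(w_l)$ equal the same integer $q$. Write $m=L_1(v)+ah_1$.

**The unconditional bound.** For a $\pm1$-valued function $\phi$, put $\Delta_w\phi(v)=\phi(v)\phi(v+w)$. These operators commute, and $\Delta_w\Delta_w=\Delta_{2w}$.

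Let $(s_2,\dots,s_k)$ be the first $k-1$ terms of the sequence $1,1,2,4,8,\dots$, and put $q'=2^{k-2}q$. For $j\in[J]$, the operator $\Delta_{js_lw_l}$ removes the $l$th factor of $F_{ah}$. Hence
$$\Delta_{js_2w_2}\cdots\Delta_{js_kw_k}F_{ah}(v)=(\Delta_{js_2q}\cdots\Delta_{js_kq}\lambda)(m)=\lambda(m)\lambda(m+q'j),$$
provided all arguments of $\lambda$ are positive. This proviso fails only for $t\ll a+J$.

The left side is a product of $2^{k-1}$ values of $F_{ah}$. It equals $1$ if these values all agree. So for either sign $\sigma$,
$$1-\lambda(m)\lambda(m+q'j)\le\sum_{\omega\in\{0,1\}^{\{2,\dots,k\}}}\Big(1-\sigma F_{ah}\Big(v+j\sum_l\omega_ls_lw_l\Big)\Big).$$
Choose $\sigma$ with $\sigma C_a(Y)=|C_a(Y)|$. Apply $\mathcal T_{a,Y}$ and average over $j\in[J]$. By (4.1) and (4.2),
$$1\le2^{k-1}\big(1-|C_a(Y)|\big)+O\big(J/a+\Theta_\lambda(q',J,c_0Y)\big)+o_{Y\to\infty}(1).$$
Take $J=\lceil\sqrt a\rceil$ and use (2.2). Lemma 4.3 then applies to the disc of radius $1-2^{1-k}$, and (1.1) gives the stated bound.

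**The conditional statement.** Define
$$\psi_J(m)=\mathbb E_{j^0,j^1\in[J]^{\{2,\dots,k\}}}\ \prod_{\omega\in\{0,1\}^{\{2,\dots,k\}}}\lambda\Big(m+q\sum_{l=2}^kj_l^{\omega_l}\Big).$$
For $l\ge2$, the $l$th factor of $F_{ah}(v+\sum_lj_lw_l)$ does not depend on $j_l$. So (2.4) gives $\psi_J\ge0$ and
$$\Big|\mathbb E_{j_2,\dots,j_k\in[J]}F_{ah}\Big(v+\sum_lj_lw_l\Big)\Big|^{2^{k-1}}\le\psi_J(m).$$
For $J\le a\le Y$, Hölder's inequality, (4.1) and (4.2) now give
$$|C_a(Y)|^{2^{k-1}}\ll\frac Ja+\frac1Y\sum_{|m|\le c_0Y}\psi_J(m).$$

The $2^{k-1}$ shifts in $\psi_J$ are distinct for all but a proportion $O(1/J)$ of the pairs $(j^0,j^1)$. The assumed case of the logarithmic Chowla conjecture therefore gives
$$\limsup_{X\to\infty}\frac1{\log X}\int_1^X|C_a(Y)|^{2^{k-1}}\frac{dY}Y\ll\frac Ja+\frac1J .$$
Take $J=\lceil\sqrt a\rceil$. By Hölder's inequality, the upper logarithmic mean of $|C_a|^2$ tends to $0$ as $a\to\infty$. Integrating Proposition 4.2 (with $a=1$) against $dY/Y$ then yields
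$$\Big(\sum_{p\le P}\frac1p\Big)\limsup_{X\to\infty}\frac1{\log X}\int_1^X|C(x)|^2\frac{dx}x=o\Big(\sum_{p\le P}\frac1p\Big)\qquad(P\to\infty).$$
So the limit superior is $0$. Cauchy–Schwarz and (1.1) complete the proof. ∎
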